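\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\tE}{\tilde{\mathbb E}}
\newcommand{\tP}{\tilde{\mathbb P}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
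\newcommand{\cY}{\mathcal Y}
\newcommand{\sF}{\mathsf F}
\newcommand{\hk}{\mathsf p}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega_N}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Non-equilibrium large deviations beyond the exponential order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Macroscopic fluctuation theory gives the exponential moments of a diffusive particle system on $N^d$ sites up to a factor $e^{o(N^d)}$. We find the next term for nonlinear zero range processes, in every dimension and arbitrarily far from the hydrodynamic limit. For $d\geq3$ and every smooth observable, the correction to the logarithm is $N^{d-2}$ times an explicit functional of the optimal path, which contains a Green--Kubo coefficient. No convexity, uniqueness or nondegeneracy is assumed. The same functional governs a second large deviations principle, at speed $N^{d-2}$, which selects among coexisting optimal paths.

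For $d\leq 2$ the correction is always $O(\log N)$. At a unique nondegenerate optimal path we show that the prefactor is a power $N^{\Gamma+o(1)}$ with an explicit, path-dependent exponent if $d=2$, and that it converges to a constant given by a Carleman--Fredholm determinant if $d=1$.
\end{abstract}

\maketitle

\section{Introduction}

The empirical density $\pi^N$ of a symmetric zero range process on a periodic lattice of $N^d$ sites converges to a solution of $\partial_t\rho=\Delta\Phi(\rho)$. The probability that it follows another path $\rho$ decays like $\exp(-N^dI(\rho))$, where
\begin{equation}\label{rate}
I(\rho)=\int_{\TT^d}S(\rho_0|\rho^{\ini})+\inf\left\{\iint\Phi(\rho)|w|^2\colon \partial_t\rho=\Delta\Phi(\rho)-2\nabla\cdot(\Phi(\rho)w)\right\}.
\end{equation}
Here $\iint$ is the integral over $[0,T]\times\TT^d$, the first term is the cost of the initial profile, and the constraint is the skeleton equation. Fehrman and Gess \cite{FG} proved that this equation is well posed, and deduced that the rate functions in the large deviations upper and lower bounds agree. In Laplace form, the large deviations principle says that for an observable $F$ of the trajectory,
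\begin{equation}\label{laplace}
Z_N(F):=\E_N\big[e^{N^dF(\pi^N)}\big]=e^{N^d\Psi(F)+o(N^d)},\qquad \Psi(F)=\sup(F-I).
\end{equation}

Formula \eqref{laplace} is the basis of macroscopic fluctuation theory (MFT) \cite{BDGJL}, and one of the motivations in \cite{FG} is to use it for the computation of rare events. However, it comes with no error bound, and the missing factor may be huge. It also does not say which path the system takes when $F-I$ has several maximizers, which cannot be excluded because $I$ is in general not convex. The purpose of this paper is to determine the next term in \eqref{laplace}.

We treat jump rates $g$ whose increments are bounded above and below, initial laws in local equilibrium, and observables that are smooth functions of smooth linear statistics of the path, with no restriction on their size (Assumption~\ref{as} and Definition~\ref{def_obs} below). The set $\cM(F)$ of optimal paths is then compact, and each of its elements comes from a smooth positive solution of
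\begin{equation}\label{system}
\begin{aligned}
-\partial_tu&=\Phi'(\rho)\Delta u+Vu, & u_T&=e^{\lambda},\\
\partial_tv&=\Phi'(\rho)\Delta v+Vv, & v_0&=\Phi(\rho^{\ini}),
\end{aligned}
\qquad\quad \Phi(\rho)=uv,
\end{equation}
where $(V,\lambda)$ is the derivative of $F$ at $\rho$. Define
\begin{equation}\label{Gamma}
\Gamma(\rho)=\begin{cases}
\displaystyle\iint\Big(\kappa(\rho)\frac{\Delta u\,\Delta v}{uv}+\frac1{12}\sum_{i=1}^d\partial_i^2u\,\partial_i^2v\Big)&\text{if }d\geq3,\\[10pt]
\displaystyle\frac1{8\pi}\iint\frac{\Phi(\rho)\Phi''(\rho)^2}{\Phi'(\rho)^3}\,\Delta u\,\Delta v&\text{if }d=2.
\end{cases}
\end{equation}
The coefficient $\kappa(r)$ is the Green--Kubo integral, in equilibrium at density $r$, of the nonlinear part $g(\eta_0)-\Phi(r)-\Phi'(r)(\eta_0-r)$ of the jump rate. It is defined by the variational formula \eqref{kappa}. The first main result holds for every observable.

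\begin{thm*}[Theorem~\ref{thm_general} below]
Let Assumption~\ref{as} hold and let $F$ be an observable. If $d\geq3$, then
\[\log Z_N(F)=N^d\Psi(F)+N^{d-2}\Big(\max_{\cM(F)}\Gamma+o(1)\Big).\]
Moreover, under the law tilted by $e^{N^dF}$, the path $\pi^N$ satisfies a large deviations principle at speed $N^{d-2}$, with rate function $\max_{\cM(F)}\Gamma-\Gamma$ on $\cM(F)$ and $+\infty$ elsewhere. If $d\leq2$, then $\log Z_N(F)=N^d\Psi(F)+O(\log N)$.
\end{thm*}

Thus for $d\geq 3$ the free energy $N^{-d}\log Z_N$ converges at rate $N^{-2}$, also at dynamical phase transitions, and this rate is attained (Remark~\ref{rem_small}). A tie between optimal paths is decided by $\Gamma$, which involves a microscopic cell problem and the anisotropy of the lattice.

In low dimensions a degeneracy of the maximum may itself contribute a power of $N$, so the precise answer requires the usual hypothesis of Laplace's method. It can always be achieved by an arbitrarily small change of $F$ (Lemma~\ref{lem_second}).

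\begin{thm*}[Theorem~\ref{thm_nondeg} below]
Let Assumption~\ref{as} hold, and suppose that $F-I$ has a unique maximizer $\rho$, which is nondegenerate. Then
\begin{align*}
Z_N(F)&=N^{\Gamma(\rho)+o(1)}\,e^{N^2\Psi(F)}&&\text{if }d=2,\\
Z_N(F)&=(1+o(1))\,e^{\mathfrak m}\,{\det}_2(1-\cK)^{-1/2}\,e^{N\Psi(F)}&&\text{if }d=1.
\end{align*}
Here $1-\cK$ is the second variation at $\rho$, and $\mathfrak m$ is the constant \eqref{mean}. If $d=1$, the fluctuations of the tilted process about $\rho$ are asymptotically Gaussian, with covariance $(1-\cK)^{-1}$.
\end{thm*}

For $d\le2$ the corrections are expressed through the coefficients of the hydrodynamic equation alone. For $d=1$ the prefactor is the Wick-ordered one-loop term of fluctuating hydrodynamics. For $d=2$ every dyadic scale between the lattice spacing and the size of the system contributes equally, and this produces the power of $N$.

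We next describe the difficulty. After a change of measure, $Z_N(F)e^{-N^d\Psi(F)}$ becomes the exponential moment of an additive functional $R_N$ of a driven, nonstationary process. The classical superexponential estimate says that $R_N=o(N^d)$. Its true size is
\[\om=1\ \ (d=1),\qquad \om=\log N\ \ (d=2),\qquad \om=N^{d-2}\ \ (d\geq3).\]
Since $R_N$ has no small coefficient, bounds up to constants do not even control $e^{R_N}$. One needs the tails of $R_N$ with the correct constant at all speeds between $\om$ and $N^d$, and the process has no duality from which to compute them.

Our main tool is Proposition~\ref{prop_dyn}. It reduces moments of order $p\geq\om$ of additive functionals of the driven process to moments under product measures. With it we show that the long wavelengths in $R_N$ form a quadratic function of finitely many martingales, controlled by the second variation. For $d\geq 2$ the short wavelengths form a constant plus one further, asymptotically orthogonal martingale, and these give $\Gamma$. Degenerate maxima are reduced to nondegenerate ones by pinning a slowly growing number of modes.

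The results concern Laplace functionals. We do not prove the local limit theorems that would be needed to reach the same precision for probabilities of sets with a sharp boundary.

\subsection{Comments on the literature}\ 

\textit{Hydrodynamic large deviations} originate in Kipnis, Olla and Varadhan \cite{KOV} and Donsker and Varadhan \cite{DV}. The zero range process was treated by Benois, Kipnis and Landim \cite{BKL}; see also \cite{KL}. The bounds were matched in \cite{FG} and, in the whole space, by Fehrman, Gess and Heydecker \cite{FGH}. Degenerate diffusions are considered by Gess and Heydecker \cite{GH}. All of these results have precision $e^{o(N^d)}$, and we are not aware of a published rate of convergence in \eqref{laplace} for a nonlinear zero range process.

\textit{Corrections to MFT} have been computed in the physics literature by Gaussian expansion of a path integral, notably for long-time current fluctuations in one dimension by Appert-Rolland, Derrida, Lecomte and van Wijland \cite{ADLW} and Imparato, Lecomte and van Wijland \cite{ILW}. Rigorous Laplace asymptotics are classical for independent variables and for diffusions, see Bolthausen \cite{Bo} and Ben Arous \cite{BA}. A singular stochastic PDE is treated by Friz and Klose \cite{FK}.

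\textit{Quantitative relative entropy estimates} at the scale $\om$ are due to Jara and Menezes \cite{JM}, who refined the method of Yau \cite{Yau}. They were extended to gradient exclusion processes by Landim and Sethuraman \cite{LS}. Bodineau and Dagallier \cite{BD} used them for the large deviations of correlations in the one-dimensional exclusion process. Our use of flows and of quadratic concentration inequalities follows \cite{JM}, and Proposition~\ref{prop_long} is a form of the second-order Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{GJ}. Estimate \eqref{ito} is a non-equilibrium version of the It\^o trick of Gubinelli and Jara \cite{GuJ}. Its proof uses a time-dependent exponent as in Gross \cite{Gr}, and the method of mixtures of de la Pe\~na, Klass and Lai \cite{dKL}.

\textit{Correctors and closed forms} come from the non-gradient method of Varadhan \cite{Va}. For their use in corrections to the law of large numbers when $d\geq3$, see Landim, Olla and Yau \cite{LOY}. The commutation relation in Lemma~\ref{lem_hodge} underlies the Bochner method of Caputo and Posta \cite{CP}, and cores for zero range generators are studied by Sethuraman \cite{Se}.

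\textit{Optimal paths} are usually described by the Hamilton equations of MFT. System \eqref{system} is their form in Hopf--Cole variables, and is Schr\"odinger's system when $\Phi$ is linear. For this point of view see Chiarini, Conforti and Tamanini \cite{CCT} and Bertini, Chetrite, Gabrielli and Jona-Lasinio \cite{BCGJ}.

\subsection{Overview}
Section~\ref{sec_var} introduces the model and studies the optimal paths. Section~\ref{sec_apriori} proves the moment estimates. In Section~\ref{sec_conc} we define $R_N$ and show that the tilted process concentrates on $\cM(F)$. The long and short wavelengths of $R_N$ are analyzed in Sections~\ref{sec_long} and~\ref{sec_short}. The main theorems are proved in Section~\ref{sec_main}.

\section{The variational problem}\label{sec_var}

We first fix the setting. We then show that optimal paths are smooth, and compute the second variation.

\subsection{The process and its observables}
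The following assumption is in force throughout.

\begin{assumption}\label{as}
Let $T>0$ and let $\rho^{\ini}\in C^\infty(\TT^d)$ be positive. Let $g\colon\mathbb N_0\to[0,\infty)$ satisfy $g(0)=0$ and $0<g_-\leq g(k+1)-g(k)\leq g_+<\infty$ for every $k$.
\end{assumption}

Let $\TT_N=(N^{-1}\Z/\Z)^d\subset\TT^d$. Sums over $x\sim y$ run over ordered pairs of neighbors, and $\Delta_N\psi(x)=N^2\sum_{y\colon y\sim x}(\psi(y)-\psi(x))$. The zero range process has generator
\[L_Nf(\eta)=N^2\sum_{x\sim y}g(\eta_x)\big(f(\eta-\delta_x+\delta_y)-f(\eta)\big),\qquad\eta\in\mathbb N_0^{\TT_N}.\]
For $\vp>0$ let $\mathsf m_\vp(k)=\vp^k/(\mathsf Z(\vp)g(1)\cdots g(k))$, normalized to be a probability. Products of $\mathsf m_\vp$ are reversible. Let $\Phi(r)$ be the value of $\vp$ for which the mean is $r$. Under $\mathsf m_{\Phi(r)}$ the mean of $g$ and the covariance of $g(k)$ and $k$ both equal $\Phi(r)$, and the variance of $k$ is $\chi(r)=\Phi(r)/\Phi'(r)$. In particular $g_-\leq\Phi'\leq g_+$. We put $\vp^{\ini}=\Phi(\rho^{\ini})$ and $S(r|r')=\int_{r'}^r\log(\Phi(s)/\Phi(r'))\,ds$.

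Let $\PP_N$ be the law of the process started from $\bigotimes_x\mathsf m_{\vp^{\ini}(x)}$. The empirical density $\pi^N_t=N^{-d}\sum_x\eta_x(t)\delta_x$ takes values in the Skorokhod space of paths of finite measures, with the weak topology on measures.

\begin{definition}\label{def_obs}
An \emph{observable} is a function
\[F(\pi)=\sF(\Lambda\pi),\qquad\Lambda\pi=\mathbf c+\Lambda^0\pi,\qquad\Lambda^0\pi=\int_0^T\langle\pi_t,\mathbf V_t\rangle\,dt+\langle\pi_T,\boldsymbol\lambda\rangle.\]
Here $E$ is a separable Hilbert space, $\mathbf c\in E$, $\mathbf V\in C^\infty([0,T]\times\TT^d;E)$, $\boldsymbol\lambda\in C^\infty(\TT^d;E)$, and $\sF\in C^3(E)$ has bounded derivatives of orders one to three. Its derivative is $F'(\pi)=(V,\lambda)=(\sF'(\Lambda\pi)\mathbf V,\sF'(\Lambda\pi)\boldsymbol\lambda)$. We write $F_N\to F$ if $\sF$ is fixed and $(\mathbf c,\mathbf V,\boldsymbol\lambda)$ converges in $E\times C^\infty\times C^\infty$. The \emph{tilted law} is $\Q_N^F=Z_N(F)^{-1}e^{N^dF(\pi^N)}\PP_N$.
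\end{definition}

The case $E=\R$, $\sF(z)=z$ gives the moment generating functions of linear statistics. Sums of observables are observables. We fix one linear map $\Lambda_*$ of the above form, with $E=\ell^2$, that is injective on continuous paths: take for the components of $\mathbf V$ a dense sequence of smooth functions with rapidly decreasing weights. With $\vartheta(s)=s/(1+s)$, we define the observable
\[P_\rho(\pi)=\vartheta\big(|\Lambda_*(\pi-\rho)|^2\big).\]

\begin{definition}
Let $\cP$ be the set of $\rho\in L^2([0,T];H^1)\cap H^1([0,T];H^{-1})$ that are bounded above and away from zero. We define $I$ on $\cP$ by \eqref{rate}, put $\Psi(F)=\sup_\cP(F-I)$, and write $\cM(F)$ for the set of maximizers.
\end{definition}

Proposition~\ref{prop_conc} will show that paths outside $\cP$ play no role. By the Riesz representation theorem, as in \cite[Section~8]{FG}, a control that is a gradient attains the infimum in \eqref{rate}, and this infimum equals
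\begin{equation}\label{dual}
\sup_{H\in C^\infty}\Big\{\langle\rho_T,H_T\rangle-\langle\rho_0,H_0\rangle-\iint\big(\rho\,\partial_tH+\Phi(\rho)(\Delta H+|\nabla H|^2)\big)\Big\}.
\end{equation}

\subsection{Optimal paths}
For a positive solution of \eqref{system} we write
\[\vp=uv,\qquad\chi=\chi(\rho),\qquad G=\frac{\Delta u}{u},\qquad\cA\psi=\Delta\psi+2\nabla\log u\cdot\nabla\psi.\]
The equations give
\begin{equation}\label{rho_eq}
\partial_t\rho=u\Delta v-v\Delta u=\cA^*\vp,
\end{equation}
which is the skeleton equation with $w=\nabla\log u$.

\begin{prop}\label{prop_reg}
For every observable, $\cM(F)$ is a nonempty compact subset of $C^\infty$. Each $\rho\in\cM(F)$ comes from a unique smooth positive solution of \eqref{system} with $(V,\lambda)=F'(\rho)$. The functions $\log u$ and $\log v$ are bounded in $C^\infty$, uniformly in $\rho$ and along convergent sequences of observables. If $F_N\to F$, then $\Psi(F_N)\to\Psi(F)$, and limit points of paths $\rho^N\in\cM(F_N)$ lie in $\cM(F)$.
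\end{prop}

\begin{proof}
\textit{Step 1: Smooth paths determine $\Psi$.} Let $\rho\in\cP$ have control $w$ and current $j=-\nabla\Phi(\rho)+2\Phi(\rho)w\in L^2$. Reflect $\rho$ evenly and $j$ oddly at $t=0$ and $t=T$, and mollify both in space and time. This preserves the continuity equation and the bounds on $\rho$. The densities converge in $L^2H^1\cap C_tL^2$, so the controls $(j+\nabla\Phi(\rho))/(2\Phi(\rho))$ converge in $L^2$. Hence $\Psi(F)$ is the supremum over smooth pairs $(\rho,w)$.

\textit{Step 2: A lattice problem.} Fix a large $M$. On $\TT_n$ consider initial data and controls $c_{xy}(t)$ with values in $[1/M,M]$, and the equation
\[\frac{d}{dt}\rho_x=n^2\sum_{y\colon y\sim x}\big(\Phi(\rho_y)c_{yx}-\Phi(\rho_x)c_{xy}\big).\]
With $l(c)=c\log c-c+1$, we maximize
\[F\Big(n^{-d}\sum_x\rho_x\delta_x\Big)-n^{-d}\sum_xS(\rho_x(0)|\rho^{\ini}(x))-n^{2-d}\int_0^T\sum_{x\sim y}\Phi(\rho_x)l(c_{xy})\,dt.\]
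A maximizer exists, because the equation is linear and the cost is convex in $c$. The lower limit of the maximum is at least $\Psi(F)$. Indeed, the cell averages of a smooth pair $(\rho,w)$ are produced by controls with $c_{xy}+c_{yx}=2$ and $c_{xy}=1+w\cdot(y-x)+o(1/n)$, and their cost converges to that of $(\rho,w)$. This uses $M$ large depending on the pair, but we now show that the maximum does not depend on $M$ beyond a fixed threshold.

Let $(V,\lambda)$ be the derivative of $F$ at a maximizer. Pontryagin's principle gives an adjoint state with
\[-\frac d{dt}H_x=V_x+\Phi'(\rho_x)n^2\sum_{y\colon y\sim x}\max_{c\in[1/M,M]}\big(c(H_y-H_x)-l(c)\big),\qquad H(T)=\lambda,\]
where $c_{xy}$ attains the maximum. Each maximum has the sign of $H_y-H_x$. Therefore $|H|\leq|\lambda|_\infty+T|V|_\infty$, which is bounded in terms of $F$ only. For large $M$ the constraints are thus inactive, so that $c_{xy}=e^{H_y-H_x}$ and $\Phi(\rho_x(0))=\vp^{\ini}(x)e^{H_x(0)}$. It follows that $u=e^H$ and $v=\Phi(\rho)/u$ solve \eqref{system} with $\Delta_n$ in place of $\Delta$.

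The maximum principle bounds $v$ above and below. Multiplying the two equations by $\Delta_nu$ and $\Delta_nv$ bounds the second differences and the time derivatives of $u$ and $v$ in $L^2$. Along a subsequence, the interpolations of $u$ and $v$ converge in $C_tL^2\cap L^2H^1$ to a solution of \eqref{system} in $W^{2,1}_2=L^2H^2\cap H^1L^2$. By Fatou's lemma, the limit $\rho\in\cP$ satisfies $F(\rho)-I(\rho)\geq\Psi(F)$.

\textit{Step 3: Regularity.} The coefficient $\Phi'(\rho)$ is scalar and lies in $[g_-,g_+]$. Multiplication by the Laplacian of the solution therefore gives bounds and uniqueness in $W^{2,1}_2$ for the two linear equations in \eqref{system}. So $u$ and $v$ are limits of classical solutions of the equations with mollified coefficients. These are uniformly H\"older continuous by the Krylov--Safonov theorem \cite{KS}. Then $\Phi'(\rho)$ is H\"older continuous, and Schauder estimates give uniform bounds of all orders by induction.

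\textit{Step 4: All maximizers.} Any $\rho\in\cM(F)$ is the only maximizer for $F-P_\rho$, and $P_\rho'(\rho)=0$. Steps 2 and 3, applied to $F-P_\rho$, show that $\rho$ is smooth and solves \eqref{system}. The remaining claims follow from the uniform bounds and from $I(\rho)=\int S(\rho_0|\rho^{\ini})+\iint\vp|\nabla\log u|^2$.
\end{proof}

\subsection{The second variation}
Fix $\rho\in\cM(F)$. Let $\cH$ be the space of pairs $z=(z_0,z_1)\in L^2(\TT^d)\times L^2([0,T]\times\TT^d;\R^d)$, with norm
\[\norm z^2=\int\chi_0z_0^2+2\iint\vp|z_1|^2.\]
Let $y=y_z$ solve the linearized skeleton equation
\[\partial_ty=\cA^*(\Phi'(\rho)y)-2\nabla\cdot(\vp z_1),\qquad y_0=\chi_0z_0.\]
The map $z\mapsto y$ is bounded into $L^2H^1\cap H^1H^{-1}$. Hence
\begin{equation}\label{K}
\langle z,\cK z\rangle=\iint G\,\Phi''(\rho)\,y^2+\sF''(\Lambda\rho)[\Lambda^0y,\Lambda^0y]
\end{equation}
defines a compact self-adjoint operator. We call $\rho$ \emph{nondegenerate} if $\langle z,\cK z\rangle<\norm z^2$ for every $z\neq0$. By compactness, this means that $\cK\leq1-\delta_0$ for some $\delta_0\in(0,1)$.

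\begin{lem}\label{lem_second}
Let $\rho\in\cM(F)$ and $\tau>0$. Then $\rho$ is the unique maximizer for $F-\tau P_\rho$, it has the same $(u,v)$, and it is nondegenerate for this observable.
\end{lem}

\begin{proof}
Let $\rho'$ be a smooth path with control $\nabla\log u+w$. Expand the square in \eqref{rate}, and eliminate the cross term by testing the equation of $\rho'$ with $\log u$. Using \eqref{system}, we obtain
\begin{equation}\label{expand}
\begin{aligned}
F(\rho')-I(\rho')-\Psi(F)\geq{}&\iint G\big(\Phi(\rho')-\vp-\Phi'(\rho)(\rho'-\rho)\big)-\int S(\rho'_0|\rho_0)-\iint\Phi(\rho')|w|^2\\
&+F(\rho')-F(\rho)-\langle F'(\rho),\rho'-\rho\rangle,
\end{aligned}
\end{equation}
with equality if $w$ is a gradient. For smooth $z$, the path $\rho'=\rho+\ve y_z$ has $w=\ve z_1+O(\ve^2)$. The right side is then $\frac{\ve^2}2(\langle z,\cK z\rangle-\norm z^2)+o(\ve^2)$, so $\cK\leq1$. The penalty subtracts $2\tau|\Lambda_*y_z|^2$ from \eqref{K}. This is positive unless $y_z=0$, and in that case \eqref{K} vanishes.
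\end{proof}

\begin{remark}\label{rem_small}
The correction $\Gamma$ is nontrivial already for linear observables. Let $\rho^{\ini}$ be constant and let $F=\tau\int_0^T\langle\pi_t,\cos2\pi x_1\rangle\,dt$ with $\tau$ small. At every maximizer $G=O(\tau)$, which gives nondegeneracy. For two maximizers, the equality case of \eqref{expand} and the energy estimate for their difference give $\norm{\rho'-\rho}_{L^2}^2\leq C|\tau|\norm{\rho'-\rho}^2_{L^2}$, which gives uniqueness. The terms of order $\tau$ in $u$ and $v$ are positive multiples of $\cos 2\pi x_1$ for $0<t<T$. Hence $\Gamma(\rho)\geq c\tau^2$ if $d\geq3$, and also if $d=2$ and $\Phi''(\rho^{\ini})\neq0$.
\end{remark}

\section{A priori estimates for the driven process}\label{sec_apriori}

This section reduces moment bounds for the process driven along an optimal path to computations with independent variables. We fix $F_N\to F$ and $\rho^N\in\cM(F_N)$. In lattice expressions, $\rho,u,v,\vp,\chi,G$ are the functions attached to $\rho^N$. By Proposition~\ref{prop_reg}, all constants are uniform in $N$ and $t$.

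Let $\nu_t=\bigotimes_x\mathsf m_{\vp(t,x)}$, with expectation $E_\nu$. The word \emph{centered} refers to $\nu_t$. The \emph{driven process}, with law $\tP$, starts from $\nu_0$ and has jump rates $N^2g(\eta_x)u_y/u_x$. We put
\[\bar\eta_x=\eta_x-\rho_x,\qquad\bar g_x=g(\eta_x)-\vp_x,\qquad W_x=\bar g_x-\Phi'(\rho_x)\bar\eta_x.\]
We write $\norm\cdot_p$ for the norm of $L^p(\tP)$, and $\norm\cdot_{p,\nu}$ for the supremum over $t$ of the norm of $L^p(\nu_t)$. A sequence $p=p_N\geq2$ is \emph{admissible} if $\om\leq p=o(N^d)$. A family of functions $(\zeta_x)$ is \emph{local} if $\zeta_x$ depends only on the sites within a fixed number of lattice steps of $x$. Norms in $\ell^q(\TT_N)$ are written $|\cdot|_q$ and, like convolutions, are not normalized.

\subsection{Fluxes}
The operator that adds a particle, and its adjoint in $L^2(\nu_t)$, are
\[a_xf(\eta)=f(\eta+\delta_x),\qquad a_x^*f(\eta)=\vp_x^{-1}g(\eta_x)f(\eta-\delta_x).\]
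The $a_x^*$ commute with each other. Let $D_x=a_x-1$, and let $\nabla_b=a_y-a_x$ for a positively oriented edge $b=(x,y)$. For a family $\zeta=(\zeta_x)$, and for a family $A=(A_b)$ which we call a \emph{flux}, put
\[D^*\zeta=\sum_xD_x^*\zeta_x,\qquad\nabla^*A=\sum_b\nabla_b^*A_b,\qquad\cE(A)=N^{-2}\sum_{b=(x,y)}(a_x^*+a_y^*)(A_b^2).\]
The driven process has generator $\tilde L=N^2\sum_{x\sim y}v_xu_y\,a_x^*(a_y-a_x)$. Define
\[s_b=\tfrac12(v_xu_y+v_yu_x),\qquad j_b=\tfrac12(v_xu_y-v_yu_x),\qquad\dot\rho=u\Delta_Nv-v\Delta_Nu.\]
Then $s_b=\vp_x+O(N^{-1})$, $j_b=O(N^{-1})$, $\dot\rho=\partial_t\rho+O(N^{-2})$ and $\sum_x\dot\rho_x=0$. Grouping the two orientations of each edge gives, for every function $U$,
\begin{equation}\label{split_gen}
N^{-2}\tilde LU=-\nabla^*(s\nabla U)+D^*\zeta^U+N^{-2}\sum_x\dot\rho_xD_xU,\qquad\zeta^U_x=\sum_{b\ni x}j_b\nabla_bU.
\end{equation}
Since $\partial_t\log\nu_t=\sum_x\bar\eta_x\partial_t\vp_x/\vp_x$ and $\tilde L^*1=\sum_x\dot\rho_x\bar g_x/\vp_x$, we also have
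\begin{equation}\label{Theta}
\Theta:=\tilde L^*1-\partial_t\log\nu_t=\sum_x\frac{\partial_t\rho_x}{\vp_x}W_x+\sum_x\frac{\dot\rho_x-\partial_t\rho_x}{\vp_x}\bar g_x.
\end{equation}

\begin{lem}\label{lem_site}
There are uniformly bounded centered functions $\xi_x,\xi'_x$ of $\eta_x$ such that
\[W_x=D_x^*\xi_x\qquad\text{and}\qquad G_x\xi_x=\beta_x\bar\eta_x+D_x^*\xi'_x,\qquad\text{where }\beta=\tfrac12G\Phi''(\rho)\chi.\]
Moreover $E_\nu[W_x\bar\eta_x^2]=\Phi''(\rho_x)\chi_x^2$.
\end{lem}

\begin{proof}
Let $\psi$ be centered under $\mathsf m=\mathsf m_\vp$, with $|\psi(k)|\leq C(1+k)$. Then $\zeta(k)=\mathsf m(k)^{-1}\sum_{i>k}\psi(i)\mathsf m(i)$ solves $D^*\zeta=\psi$. It is bounded because $\mathsf m(k+i)/\mathsf m(k)\leq(\vp/g_-)^ik!/(k+i)!$. Also $E[\zeta]=E[\zeta D\eta]=E[\psi\eta]$. We apply this to $W$, which is orthogonal to $\eta$, and obtain $\xi$. Differentiating the mean of $W$ twice with respect to the logarithm of the fugacity gives $E[W\bar\eta^2]=\Phi''\chi^2$. On the other hand $E[W\bar\eta^2]=E[\xi D\bar\eta^2]=2E[\xi\bar\eta]$. So $G\xi-\beta\bar\eta$ is centered and orthogonal to $\eta$, and a second application gives $\xi'$.
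\end{proof}

Let $(\grad h)_{(x,y)}=h_y-h_x$, and let $-\dv$ be the adjoint of $\grad$. Let $\hk_s$ be the heat kernel of $\dv\grad=N^{-2}\Delta_N$, with $\hk_\infty=N^{-d}$. For $0\leq\ell<L\leq N$, or for $(\ell,L)=(0,\infty)$, put $k_{\ell,L}=\int_{\ell^2}^{L^2}\grad\hk_s\,ds$. Since $\nabla^*A=-D^*\dv A$,
\begin{equation}\label{flow}
D^*\big((\hk_{\ell^2}-\hk_{L^2})*\zeta\big)=\nabla^*(k_{\ell,L}*\zeta),\qquad\text{and in particular}\quad D^*\zeta=\nabla^*(k_{0,\infty}*\zeta)+D^*\bar\zeta,
\end{equation}
where $\bar\zeta=N^{-d}\sum_x\zeta_x$. Up to a constant times $e^{-cs/N^2}$, the quantities $|\grad\hk_s|_1$ and $\hk_s(0)-N^{-d}$ are bounded by $s^{-1/2}$ and $(1+s)^{-d/2}$. These standard bounds give
\begin{equation}\label{kernel}
|k_{\ell,L}|_1\leq C(L\wedge N),\qquad|k_{\ell,L}|_2^2=\int_{\ell^2}^{L^2}\big(\hk_{s+\ell^2}(0)-\hk_{s+L^2}(0)\big)ds\leq C\int_{\ell^2}^{(L\wedge N)^2}\frac{ds}{(1+s)^{d/2}}.
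\end{equation}
In particular $N^{d-2}|k_{0,\infty}|_2^2\leq C\om$.

\subsection{Estimates under the product measure}

\begin{lem}\label{lem_static}
Let $\psi$ and $\zeta$ be local and centered. Assume that $|\zeta_x|\leq1$, and that $\psi_x$ grows at most linearly in the occupation numbers, uniformly in $x$. The following hold for every $p\geq2$.
\begin{enumerate}[(i)]
\item For real coefficients $c_x$, $\norm{\sum_xc_x\psi_x}_{p,\nu}\leq C(\sqrt p\,|c|_2+p|c|_\infty)$.
\item For every kernel $k$ and every $L\geq|k|_1$,
\[\log E_\nu\exp\big(cN^2L^{-2}\cE(k*\zeta)\big)\leq CN^dL^{-2}|k|_2^2.\]
Consequently $\norm{\cE(k*\zeta)}_{p,\nu}\leq C(N^{d-2}|k|_2^2+pN^{-2}|k|_1^2)$.
\item $E_\nu\exp(c|D^*\bar\zeta|)\leq C$. Consequently $\|D^*\bar\zeta\|_{p,\nu}\leq Cp$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), split the sum into boundedly many sums of independent variables and use Bernstein's inequality.

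For (ii) we may take $L=1$. By H\"older's inequality we may also assume that the nonzero $\zeta_y$ have disjoint supports. We have $N^2\cE(A)\leq C\sum_x\eta_x\sum_{b\ni x}A_b(\eta-\delta_x)^2$. At most one $\zeta_y$ depends on $\eta_x$. Removing it from $A_b$ costs $C|k|_\infty^2\sum_x\eta_x$, which satisfies the claimed bound. There remain $2d$ expressions of the form
\[\sum_x\eta_x\Big(\sum_yk_{xy}\zeta_y\Big)^2.\]
Here $k_{xy}=0$ if $\zeta_y$ depends on $\eta_x$, the absolute row and column sums of $(k_{xy})$ are at most one, and $\sum k_{xy}^2\leq N^d|k|_2^2$.

Partition $\TT_N$ into the supports and single sites, and color the blocks red or blue by independent fair coins. By Jensen's inequality, the expression is at most the average over colorings of $8\sum_{x\text{ red}}\eta_xS_x^2$, where $S_x=\sum_{y\text{ blue}}k_{xy}\zeta_y$. By convexity it suffices to treat one coloring. Since $S_x^2\leq1$, integration over the red sites bounds the exponential moment by $E_\nu\exp(Cc|S|_2^2)$. Let $\gamma$ be a standard Gaussian vector. Writing $e^{a|S|_2^2}=E_\gamma e^{\sqrt{2a}\,\gamma\cdot S}$ and using Hoeffding's lemma, we bound this by
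\[E_\gamma\exp\Big(C'c\sum_y\Big(\sum_x\gamma_xk_{xy}\Big)^2\Big)\leq\exp\Big(C''\sum_{x,y}k_{xy}^2\Big).\]
The last step holds for small $c$ because the matrix has operator norm at most one.

For (iii), note that $D^*\bar\zeta=\bar\zeta\sum_x\bar g_x/\vp_x+O(N^{-d}\sum_x\eta_x)$. If the first term exceeds $s$ in modulus, then either $|\bar\zeta|>(s/N^d)^{1/2}$ or $|\sum_x\bar g_x/\vp_x|>\max\{s,(sN^d)^{1/2}\}$. Both events have probability at most $Ce^{-cs}$, by the inequalities of Hoeffding and Bernstein.
\end{proof}

\subsection{Estimates for the dynamics}
In the next proposition the functions and fluxes may depend on time. They are assumed bounded in time for each fixed configuration.

\begin{prop}\label{prop_dyn}
There exists $C$ such that, for every admissible $p$, every $t\leq T$, every function $X$ and every flux $A$,
\begin{align}
\norm{X(t,\eta(t))}_p&\leq C\norm X_{Cp,\nu},\label{transfer}\\
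\Big\|\int_0^t\nabla^*A\,ds\Big\|_p&\leq C\sqrt p\,\norm{\cE(A)}_{Cp,\nu}^{1/2}.\label{ito}
\end{align}
For $\zeta$ as in Lemma~\ref{lem_static}, with a constant depending also on its range,
\begin{equation}\label{BG}
\Big\|\int_0^tD^*\zeta\,ds\Big\|_p\leq Cp.
\end{equation}
\end{prop}

\begin{proof}
\textit{Step 1: Two inequalities for densities.} Let $f$ be a finitely supported probability density with respect to $\nu_t$. Put $\Ent(f)=E_\nu[f\log f]$ and $\cD(f)=2N^2\sum_bs_bE_\nu[(\nabla_b\sqrt f)^2]$. From $\nabla_bf=(\sqrt{a_xf}+\sqrt{a_yf})\nabla_b\sqrt f$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|E_\nu[f\,\nabla^*A]|\leq C\,\cD(f)^{1/2}E_\nu[f\,\cE(A)]^{1/2}.
\end{equation}
By Lemma~\ref{lem_site}, the first sum in \eqref{Theta} is $D^*\zeta$ with $\zeta$ bounded and centered. We decompose it by \eqref{flow}, and then apply \eqref{CS}, the entropy inequality and Lemma~\ref{lem_static}. The second sum has logarithmic exponential moment $O(N^{d-4})$. This gives
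\begin{equation}\label{yau}
E_\nu[f\Theta]\leq\tfrac12\cD(f)+C_0(\Ent(f)+\om).
\end{equation}

\textit{Step 2: A Feynman--Kac estimate.} For $\tau\in\R$ put $U=\tau\nabla^*A-\frac12C_1\tau^2\cE(A)$. We work on the finite invariant set of configurations with at most $n$ particles, and let $n\to\infty$ at the end. On this set,
\[h_t(\eta)=\nu_t(\eta)^{-1}\,\tE\big[e^{\int_0^tU};\,\eta(t)=\eta\big]\qquad\text{solves}\qquad\partial_th=\tilde L^*h+(U-\partial_t\log\nu_t)h.\]
Let $\theta=\frac12e^{-C_0t}$, $q=1/(1-\theta)$ and $f=h^q/E_\nu[h^q]$. Differentiation gives
\[\frac d{dt}\log\norm{h}_{L^q(\nu_t)}=\theta'\Ent(f)+E_\nu[f^{1-\theta}\tilde Lf^\theta]-\theta E_\nu[f\,\partial_t\log\nu_t]+E_\nu[fU].\]
For $a,b\geq0$ and $\theta\leq\frac12$ we have $a^{1-\theta}b^\theta\leq2\theta\sqrt{ab}+(1-2\theta)a$. Equivalently,
\[a^{1-\theta}(b^\theta-a^\theta)\leq\theta(b-a)-\theta(\sqrt b-\sqrt a)^2.\]
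Hence $E_\nu[f^{1-\theta}\tilde Lf^\theta]\leq\theta E_\nu[f\tilde L^*1]-\theta\cD(f)$. By \eqref{yau} and $\theta'=-C_0\theta$, the derivative is at most $C_0\om-\frac\theta2\cD(f)+E_\nu[fU]$. By \eqref{CS}, this is at most $C_0\om$ if $C_1$ is large, independently of $\tau$ and $A$. We conclude that $\norm{h_t}_{L^q(\nu_t)}\leq e^{C\om}$.

\textit{Step 3: Moments.} For $\tau=0$, H\"older's inequality gives $\tE|X|^p\leq e^{C\om}\norm X_{p/\theta,\nu}^p$. Since $p\geq\om$, this is \eqref{transfer}.

Now let $J=\int_0^t\nabla^*A$ and $B^2=C_1\int_0^t\cE(A)$. Step 2 gives $\tE\exp(\tau J-\tau^2B^2/2)\leq e^{C\om}$ for all $\tau$. Put $\sigma=\norm B_{2p}$, which we may assume finite and positive. Averaging over a centered Gaussian $\tau$ of variance $\sigma^{-2}$ yields
\[\tE\Big[\frac{\sigma}{\sqrt{\sigma^2+B^2}}\exp\frac{J^2}{2(\sigma^2+B^2)}\Big]\leq e^{C\om}.\]
By the Cauchy--Schwarz inequality, $\tE\exp(J^2/(4\sigma^2+4B^2))\leq Ce^{C\om}$. Thus $J/\sqrt{\sigma^2+B^2}$ has $L^{2p}$ norm at most $C\sqrt p$, and $\norm J_p\leq C\sqrt p\,\sigma$. Bounding $\sigma$ by \eqref{transfer} proves \eqref{ito}. Finally, \eqref{BG} follows from \eqref{flow}, \eqref{kernel}, \eqref{transfer}, \eqref{ito} and Lemma~\ref{lem_static}.
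\end{proof}

We will often use the following consequence of Lemma~\ref{lem_static}(i) and \eqref{transfer}, and refer to it as the \emph{law of large numbers}. The spatial average of a local family of linear growth differs from its $\nu_t$-mean by $O((p/N^d)^{1/2})=o(1)$, in both $\norm\cdot_{p,\nu}$ and $\norm\cdot_p$.

\section{Concentration on optimal paths}\label{sec_conc}

We now express $Z_N$ through the driven process, and show that macroscopic departures from $\cM(F)$ can be discarded. Define $R_N=R^{\rm nl}+R^{\rm obs}+R^{\rm lat}$, where
\begin{gather*}
R^{\rm nl}=\int_0^T\sum_xG_xW_x\,dt=\int_0^TD^*(G\xi)\,dt,\qquad R^{\rm lat}=\int_0^T\sum_xg(\eta_x)\frac{(\Delta_Nu-\Delta u)_x}{u_x}\,dt,\\
R^{\rm obs}=N^d\big(F_N(\pi^N)-F_N(\rho^N)-\langle F_N'(\rho^N),\pi^N-\rho^N\rangle\big).
\end{gather*}
The fluctuation field is $Y_t(\psi)=N^{-d/2}\sum_x\psi(x)\bar\eta_x(t)$. For admissible $p$ it satisfies
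\begin{equation}\label{Ybound}
\norm{Y_t(\psi)}_p\leq C\sqrt p\,|\psi|_\infty.
\end{equation}

\begin{lem}\label{lem_RN}
We have $\Q_N^{F_N}=e^{R_N}\tP/\tE e^{R_N}$ and
\[\log Z_N(F_N)=N^d\Psi(F_N)+\log\tE e^{R_N}+o(1).\]
For admissible $p$ we have $\norm{R_N}_p\leq Cp$. Up to errors $o(p)$ in $\norm\cdot_p$,
\[R^{\rm obs}=\tfrac12\sF''[\Lambda^0Y,\Lambda^0Y]\qquad\text{and}\qquad R^{\rm lat}=\frac{N^{d-2}}{12}\iint\sum_i\partial_i^2u\,\partial_i^2v.\]
\end{lem}

\begin{proof}
Girsanov's formula and the equation for $u$ give
\[\log\frac{d\tP}{d\PP_N}=N^d\langle F_N'(\rho^N),\pi^N\rangle-\sum_x\log\frac{\mathsf Z(\vp_0)}{\mathsf Z(\vp^{\ini})}-\int_0^T\sum_x\Big(g(\eta_x)\frac{\Delta_Nu}u-\Phi'(\rho)G\eta_x\Big)dt.\]
Evaluating \eqref{dual} at its optimizer $H=\log u$ gives
\[\Psi(F_N)=F_N(\rho^N)-\langle F_N'(\rho^N),\rho^N\rangle+\int\log\frac{\mathsf Z(\vp_0)}{\mathsf Z(\vp^{\ini})}+\iint G(\vp-\Phi'(\rho)\rho).\]
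Riemann sums of smooth periodic functions are accurate to all orders. Hence $N^dF_N(\pi^N)-\log(d\tP/d\PP_N)$ equals $N^d\Psi(F_N)+R_N$ plus a deterministic $o(1)$. This proves the two identities.

Let $V_i$ and $\lambda_i$ be the coordinates of $\mathbf V$ and $\boldsymbol\lambda$ in an orthonormal basis. By Sobolev embedding, $\sum_i(|V_i|_\infty^2+|\lambda_i|_\infty^2)$ converges, uniformly in $N$. So \eqref{Ybound} gives $\||\Lambda^0Y|\|_p\leq C\sqrt p$, and the cubic Taylor remainder in $R^{\rm obs}$ is $O(p^{3/2}N^{-d/2})=o(p)$. The formula for $R^{\rm lat}$ follows from $\Delta_Nu-\Delta u=\frac1{12}N^{-2}\sum_i\partial_i^4u+O(N^{-4})$ and the law of large numbers. The term $R^{\rm nl}$ is bounded by \eqref{BG}.
\end{proof}

\begin{prop}\label{prop_conc}
Let $F_N\to F$, and let $\Q_N$ be $\Q_N^{F_N}$ conditioned on an event of probability $e^{-o(N^d)}$. Then the laws of $\pi^N$ under $\Q_N$ are tight, and their limit points are carried by $\cM(F)$. Along a convergent subsequence, $\int_0^TN^{-d}\sum_x\psi(t,x)g(\eta_x)\,dt$ converges jointly with $\pi^N$ to $\iint\psi\,\Phi(\pi)$, for every continuous $\psi$.
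\end{prop}

\begin{proof}
\textit{Step 1: Bounds on the density.} Let $\PP_{\rm eq}$ be the stationary process with fugacity one. The density of $\Q_N^{F_N}$ with respect to $\PP_{\rm eq}$ is proportional to $e^\Xi$, where $\Xi=N^dF_N(\pi^N)+\sum_x\eta_x(0)\log\vp^{\ini}(x)$. Under $\PP_{\rm eq}$ and given $\eta(t)$, the future and the reversed past are independent zero range processes. Since $g$ is increasing, the processes started from $\eta$ and $\eta+\delta_x$ can be coupled so that they always differ by one particle. This changes $\Xi$ by at most a constant $B$. The density $f_t$ of the marginal at time $t$ therefore satisfies $e^{-B}\leq a_xf_t/f_t\leq e^B$. By Harris' inequality, this marginal lies stochastically between the product measures with fugacities $e^{-B}$ and $e^B$.

Macroscopic violations of the resulting bounds have probability $e^{-cN^d}$, so they remain negligible after conditioning. Thus the mass of $\pi^N$ is uniformly integrable under $\Q_N$, and continuous limit paths have densities bounded above and away from zero. Also $H(\Q_N|\PP_{\rm eq})\leq CN^d$, where $H$ denotes relative entropy.

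\textit{Step 2: Tightness and replacement.} Consider the event that the mass is at most $K$ and that $\langle\pi^N,\psi\rangle$, for a smooth $\psi$, oscillates by more than $a$ on some time interval of length $\delta$. For small $\delta$ and large $N$, the exponential martingale inequality bounds its $\PP_{\rm eq}$-probability by $\exp(-cN^da^2/(K\delta))$. The entropy inequality then gives tightness, and continuity of the limit paths.

The time average of the marginals of $\Q_N$ has entropy $O(N^d)$. By the Donsker--Varadhan and Feynman--Kac formulas, its Dirichlet form for $L_N$ is at most $H(\Q_N|\PP_{\rm eq})/T=O(N^d)$. We apply the replacement lemma \cite[Chapter~5, Section~3], which holds since $g$ is Lipschitz and $\mathsf Z$ is finite everywhere. It states that, uniformly over laws with these two bounds, the mean of
\[N^{-d}\sum_x\big|g^{\ve}(x)-\Phi(\eta^{\ve}(x))\big|\]
vanishes as $N\to\infty$ and then $\ve\to0$. Here the superscript denotes the average over the box of radius $\ve$ about $x$. This proves the last claim of the proposition.

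\textit{Step 3: Identification of the limit.} Let $\Q$ be a limit point. If $\mathfrak e_1,\dots,\mathfrak e_n$ are positive variables with $\PP_N$-mean one, then $\E_{\Q_N}[\max_i\log\mathfrak e_i]\leq H(\Q_N|\PP_N)+\log n$. We take for $\mathfrak e_i$ smooth product tilts of the initial law, multiplied by the exponential martingales of $N^d\langle\pi^N,H\rangle$. By Step 2 and monotone convergence,
\[\E_\Q[I^0]\leq\liminf N^{-d}H(\Q_N|\PP_N),\]
where $I^0$ is the sum of the initial cost and \eqref{dual}.

Since $\PP_{\rm eq}$ is reversible, the same argument shows that \eqref{dual} is almost surely finite for the time-reversed path. As $\rho$ is bounded, both $\partial_t\rho-\Delta\Phi(\rho)$ and $\partial_t\rho+\Delta\Phi(\rho)$ then belong to $L^2H^{-1}$. So $\Q$ is carried by $\cP$, where $I^0=I$. Finally,
\[\log Z_N(F_N)=N^d\,\E_{\Q_N}[F_N]-H(\Q_N|\PP_N)+o(N^d).\]
By Lemma~\ref{lem_RN} and Jensen's inequality, the left side is at least $N^d\Psi(F_N)-C\om$. Hence $\E_\Q[F-I]\geq\Psi(F)$, and $\Q$ is carried by $\cM(F)$.
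\end{proof}

\section{Long wavelengths}\label{sec_long}

In this section and the next we assume that $\rho^N\to\rho$ in $C^\infty$. Continuum objects such as $\cH$ and $\cK$ refer to the limit. For $\ve\in(0,1)$, identity \eqref{flow} splits $R^{\rm nl}$ into
\[R^{\rm long}_\ve=\int_0^TD^*\big(\hk_{\ve^2N^2}*(G\xi)\big)dt\qquad\text{and}\qquad R^{\rm short}_\ve=\int_0^T\nabla^*\big(k_{0,\ve N}*(G\xi)\big)dt.\]
By \eqref{kernel}, \eqref{ito} and Lemma~\ref{lem_static}(ii),
\begin{equation}\label{short_bound}
\|R_\ve^{\rm short}\|_p\leq C(\sqrt{p\,\om}+\ve p),\qquad\text{and}\qquad\|R_\ve^{\rm short}\|_p\leq C\sqrt\ve\,p\ \text{ if }d=1.
\end{equation}
Our goal here is to approximate $R^{\rm long}_\ve+R^{\rm obs}$ by a quadratic form in finitely many martingales.

\subsection{The fluctuation martingales}
Call $h=(h_0,h_1)\in\cH$ \emph{regular} if it is smooth apart from finitely many jumps in time. Let $\mathcal N_{xy}$ be the compensated number of jumps from $x$ to $y$ under $\tP$. For regular $h$ put
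\[M(h)=Y_0(h_0)+N^{-d/2}\sum_{x\sim y}\int_0^Th_1(t,x)\cdot(y-x)\,d\mathcal N_{xy}(t).\]
For a sum of a linear function of $\bar\eta(0)$ and a martingale, the \emph{bracket} is the covariance of the first term plus the predictable covariation of the second at time $T$. By the law of large numbers, the bracket of $M(h)$ and $M(h')$ converges in $\norm\cdot_p$ to $\langle h,h'\rangle_\cH$, for every admissible $p$.

Given $t$ and a smooth $\psi$, let $(\psi_s)_{s\leq t}$ solve
\begin{equation}\label{backward}
\partial_s\psi_s+\Phi'(\rho)\cA\psi_s=0,\qquad\psi_t=\psi.
\end{equation}
Put $h^{t,\psi}=(\psi_0,\mathbf 1_{\{s\leq t\}}\nabla\psi_s)$. Then $\langle y_z(t),\psi\rangle=\langle z,h^{t,\psi}\rangle_\cH$.

\begin{lem}\label{lem_linear}
Let $p$ be admissible and let $[h]=|h_0|_\infty+\norm{h_1}_{L^2_tL^\infty_x}$. Then
\[\norm{M(h)}_p\leq C\sqrt p\,\big([h]+N^{-1}|h_1|_\infty\big)\qquad\text{and}\qquad\|Y_t(\psi)-M(h^{t,\psi})\|_p=o(\sqrt p).\]
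The second estimate is uniform in $t$ and in $\psi$ in bounded subsets of $C^\infty$.
\end{lem}

\begin{proof}
The mass is conserved. Given $\eta(0)$, the martingale in $M(h)$ therefore has predictable variation at most $C[h]^2N^{-d}\sum_x\eta_x(0)$, and jumps at most $N^{-d/2-1}|h_1|_\infty$. Bernstein's inequality for martingales and \eqref{Ybound} give the first bound.

For the second, solve \eqref{backward} with the coefficients of $\rho^N$. By \eqref{rho_eq},
\[(\partial_s+\tilde L)\sum_x\psi_s(x)\bar\eta_x=\sum_x(\cA\psi_s)(x)W_x+O\Big(N^{-2}\sum_x(1+\eta_x)\Big).\]
By \eqref{BG} the time integral is $O(p)$, so it contributes $O(pN^{-d/2})=o(\sqrt p)$ to $Y_t(\psi)$. The initial term and the Dynkin martingale add up to $M(h^{t,\psi})+o(\sqrt p)$, by the argument used for the first bound.
\end{proof}

The next lemma is a standard moderate deviations statement, compare \cite{De}.

\begin{lem}\label{lem_md}
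Let $p\to\infty$. Let $X_N\in\R^n$ be the sum of a linear function of $\bar\eta(0)$ and a stochastic integral against the $\mathcal N_{xy}$. Assume that the coefficients and integrands are bounded by a deterministic $o(1)$, and that the bracket $\Sigma_N$ satisfies $\norm{\Sigma_N/p-\Sigma}_p\to0$ for a fixed matrix $\Sigma$. Then $X_N/p$ satisfies a large deviations principle at speed $p$, whose rate function is the Legendre transform of $\frac12\tau\cdot\Sigma\tau$.
\end{lem}

\begin{proof}
For each $\delta>0$, the event $|\Sigma_N/p-\Sigma|>\delta$ has probability $o(1)^p$. So we may stop the martingale when the trace of the bracket reaches a large multiple of $p$. Let $K(\tau)$ be the exponential compensator, for which $\tE e^{\tau\cdot X_N-K(\tau)}=1$. Since the coefficients are small, $K(\tau)=\frac12\tau\cdot\Sigma_N\tau+o(p)$. Hence every fixed multiple of $K(\tau)-\frac p2\tau\cdot\Sigma\tau$ has exponential moment $e^{o(p)}$. H\"older's inequality, applied with the exponential martingales at $a\tau$ and $\tau/a$ as $a\downarrow1$, gives $p^{-1}\log\tE e^{\tau\cdot X_N}\to\frac12\tau\cdot\Sigma\tau$. The claim follows from the G\"artner--Ellis theorem.
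\end{proof}

\subsection{The quadratic form}
For centered, uniformly Lipschitz functions $\psi_x,\psi'_x$ of $\eta_x$, define the centered product
\[\Pi(\psi,\psi')=N^{-d}\sum_{x,y}\big(\psi_x\psi'_y-E_\nu[\psi_x\psi'_y]\big).\]

\begin{lem}\label{lem_product}
Let $\psi'_x=D_x^*\zeta_x$, where $\zeta_x$ is a bounded centered function of $\eta_x$. Then $\|\int_0^T\Pi(\psi,\psi')\,dt\|_p=o(p)$ for admissible $p$.
\end{lem}

\begin{proof}
Let $\bar\psi=N^{-d}\sum_x\psi_x$ and $A=k_{0,\infty}*\zeta$. By \eqref{flow} and the rule $f\,a_x^*h=a_x^*(h\,a_xf)$,
\[\bar\psi\,D^*\zeta=\bar\psi\,D^*\bar\zeta+\nabla^*(\bar\psi A)+N^{-d}\sum_xa_x^*\big((\zeta_x-\bar\zeta)D_x\psi_x\big).\]
We have $\|\bar\psi\|_{Cp,\nu}=o(1)$ and $\cE(\bar\psi A)\leq(|\bar\psi|+CN^{-d})^2\cE(A)$. By Lemma~\ref{lem_static} and Proposition~\ref{prop_dyn}, the time integrals of the first two terms are $o(p)$. By the law of large numbers, the last term is $N^{-d}\sum_xE_\nu[\zeta_xD_x\psi_x]+o(1)$. This is the constant subtracted in the definition of $\Pi$.
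\end{proof}

Let $\mathsf e_m(x)=e^{2\pi im\cdot x}$. For a field $Y$ define
\begin{equation}\label{Reps}
\cR_\ve(Y)=\sum_{m\in\Z^d}e^{-4\pi^2\ve^2|m|^2}\int_0^T\Big(Y_t(\mathsf e_m/\chi)\,Y_t(\beta\mathsf e_{-m})-\int_{\TT^d}\beta\Big)dt+\frac12\sF''(\Lambda\rho)[\Lambda^0Y,\Lambda^0Y].
\end{equation}

\begin{prop}\label{prop_long}
For admissible $p$ we have $\|R^{\rm long}_\ve+R^{\rm obs}-\cR_\ve(Y)\|_p=o(p)$. Given $\delta>0$, for all small $\ve$ there exist regular orthonormal $h^1,\dots,h^n$, a quadratic form $q$ on $\R^n$ and a constant $b$, none depending on $p$, such that with $\mathbf M=(M(h^i))_{i\leq n}$,
\[\limsup_{N\to\infty}p^{-1}\norm{\cR_\ve(Y)-q(\mathbf M)-b}_p\leq\delta,\qquad\big|q\big((\langle z,h^i\rangle)_i\big)-\tfrac12\langle z,\cK z\rangle\big|\leq\delta\norm z^2.\]
\end{prop}

\begin{proof}
Expand $\hk_{\ve^2N^2}$ in Fourier modes. Its multipliers are at most $e^{-c\ve^2|m|^2}$ and converge to those in \eqref{Reps}. The mode $m$ contributes the centered function
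\[N^{-d}\sum_{x,y}\mathsf e_m(x)\mathsf e_{-m}(y)G_yD_x^*\xi_y.\]
For $x\neq y$ we have $D_x^*\xi_y=\xi_y\bar g_x/\vp_x$. By the law of large numbers on the diagonal, this function equals $\Pi(\mathsf e_m\bar g/\vp,\mathsf e_{-m}G\xi)+o(1)$, and it is $O(p)$ uniformly in $m$. By Lemma~\ref{lem_site},
\[\bar g_x/\vp_x=\bar\eta_x/\chi_x+D_x^*\xi_x/\vp_x\qquad\text{and}\qquad G_x\xi_x=\beta_x\bar\eta_x+D_x^*\xi'_x.\]
Lemma~\ref{lem_product} allows us to drop the last term in each factor. Together with Lemma~\ref{lem_RN}, this proves the first claim.

Evaluated at $y_z$, the quadratic part of \eqref{Reps} is
\begin{equation}\label{Keps}
\tfrac12\langle z,\cK_\ve z\rangle:=\int_0^T\big\langle y/\chi,e^{\ve^2\Delta}(\beta y)\big\rangle\,dt+\tfrac12\sF''(\Lambda\rho)[\Lambda^0y,\Lambda^0y].
\end{equation}
Since $z\mapsto y_z$ is bounded into $L^2H^1$, we have $\cK_\ve\to\cK$ in operator norm. Fix a small $\ve$. By \eqref{Ybound}, we may keep finitely many $m$ and finitely many coordinates of $E$, at the cost of an arbitrarily small multiple of $p$. Finitely many processes $Y_t(\psi(t))$ with smooth $\psi$ remain. By Lemma~\ref{lem_linear} we may replace them by $M(h^{t,\psi(t)})$. The map $t\mapsto h^{t,\psi(t)}$ is continuous for the norm $[\,\cdot\,]$, so we may then replace $t$ by the nearest point of a fine grid. The result is a constant plus a quadratic form in finitely many $M(h)$, and we choose an orthonormal basis of the span of these $h$. The same truncations change \eqref{Keps} by an arbitrarily small multiple of $\norm z^2$.
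\end{proof}

\section{Short wavelengths}\label{sec_short}

Throughout this section $d\geq2$ and $p=\om$. We show that $R^{\rm short}_\ve$ is close to a constant plus a martingale. The martingale comes from a corrector, which is local when $d\geq3$ and quadratic when $d=2$.

For $d=2$ we set $\kappa=(\Phi''\chi)^2/(8\pi\Phi')$. For $d\geq3$, let $E_r$ be the expectation under the product of $\mathsf m_{\Phi(r)}$ on $\Z^d$, and define $W$, $\xi$ and $a^*$ with respect to it. Let $\tau_x$ be the translations and $b_i=(0,e_i)$. For a local function $f$, the formal sum $\hat f=\sum_x\tau_xf$ has well-defined gradients $\nabla_b\hat f$. We set
\begin{equation}\label{kappa}
\kappa(r)=\sup_{f\text{ bounded, local}}\Big\{2\sum_xE_r[W_xf]-\Phi(r)\sum_{i=1}^dE_r\big[(\nabla_{b_i}\hat f)^2\big]\Big\}.
\end{equation}
We will see that $\kappa$ is finite and continuous. In both cases put
\[\Gamma_1=\iint\kappa(\rho)\,G\,\frac{\partial_t\rho}\vp\qquad\text{and}\qquad\Gamma_2=\iint\kappa(\rho)\,G^2.\]
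By \eqref{rho_eq},
\begin{equation}\label{sum}
\Gamma_1+\Gamma_2=\iint\kappa(\rho)\frac{\Delta u\,\Delta v}{uv}.
\end{equation}

\begin{prop}\label{prop_short}
Given $\delta>0$, for all small $\ve$ there exist a number $\Gamma_2'\geq 0$ with $|\Gamma_2'-\Gamma_2|\leq\delta$ and a stochastic integral $X$ against the $\mathcal N_{xy}$, with integrands bounded by a deterministic $o(1)$, such that
\[\limsup_{N\to\infty}\om^{-1}\log\tP\big(|R_\ve^{\rm short}-\om\Gamma_1-X|>\delta\om\big)\leq-1/\delta.\]
Moreover $\norm{\langle X\rangle-2\om\Gamma_2'}_p=o(\om)$, and $\norm{\langle X,M(h)\rangle}_p=o(\sqrt{\om})$ for every regular $h$.
\end{prop}

Both cases start from the same decomposition. For a function $U_t(\eta)$, let $X$ be the Dynkin martingale of $N^{-2}U$ at time $T$. By \eqref{split_gen},
\begin{equation}\label{decomp}
R_\ve^{\rm short}=X+\int_0^T\nabla^*\big(k_{0,\ve N}*(G\xi)-s\nabla U\big)dt+\int_0^TD^*\zeta^Udt+\mathcal B,
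\end{equation}
where
\[\mathcal B=N^{-2}\Big(\int_0^T\Big(\partial_tU+\sum_x\dot\rho_xD_xU\Big)dt-U_T+U_0\Big).\]
We call the two integrals in \eqref{decomp} the \emph{flux term} and the \emph{drift term}. Their integrands are centered. Therefore, replacing each term of $\mathcal B$ by its $\nu_t$-mean gives
\begin{equation}\label{Bmean}
\bar{\mathcal B}=N^{-2}\int_0^T\Big(E_\nu[(\partial_t+\tilde L)U]-\frac d{dt}E_\nu[U]\Big)dt=N^{-2}\int_0^TE_\nu[U\Theta]\,dt.
\end{equation}
With $\nabla_{xy}=a_y-a_x$, the brackets are
\begin{equation}\label{brackets}
\begin{aligned}
\langle X\rangle&=N^{-2}\int_0^T\sum_{x\sim y}v_xu_y\,a_x^*\big((\nabla_{xy}U)^2\big)dt,\\
\langle X,M(h)\rangle&=N^{-d/2}\int_0^T\sum_{x\sim y}v_xu_y\,h_1\cdot(y-x)\,a_x^*(\nabla_{xy}U)\,dt.
\end{aligned}
\end{equation}
By Markov's inequality, the probability bound follows if the error in $\norm\cdot_p$ can be made an arbitrarily small multiple of $\om$.

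\subsection{Dimensions three and higher}
Fix $r>0$ and $\vp=\Phi(r)$. A \emph{stationary flux} is a family $A_{(x,x+e_i)}=\tau_xA_{b_i}$, with norm $\norm A_r^2=\sum_iE_r[A_{b_i}^2]$. A \emph{gradient} is a flux $\nabla\hat f$ with $f$ bounded and local. A \emph{curl} is a flux
\[C_b=\sum_{b'}\nabla^*_{b'}\Omega_{b'b}.\]
Here $\Omega_{b'b}=-\Omega_{bb'}$ is a translation covariant family of bounded local functions. We require $\Omega_{b'b}$ to vanish when $b$ and $b'$ are far apart, and when an endpoint of $b$ or $b'$ has a large occupation number. Curls are thus bounded.

\begin{lem}\label{lem_hodge}
Gradients are orthogonal to curls. Their sum is dense in the space of square integrable stationary fluxes of mean zero.
\end{lem}

\begin{proof}
Both have mean zero. Their scalar product pairs the antisymmetric $\Omega_{b'b}$ with the symmetric $\nabla_{b'}\nabla_b\hat f$, so it vanishes by translation invariance.

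Let $A$ have mean zero and be orthogonal to both classes. By truncation, $A$ is also orthogonal to the gradients and curls built from the space $\mathcal C$ of local functions of polynomial growth. Let $\mathcal S=-\vp\sum_b\nabla_b^*\nabla_b$ be the generator on $\Z^d$, and let $\alpha_x=g(\eta_x+1)-g(\eta_x)$. We have $\vp[a_x,a_y^*]=\alpha_x\mathbf 1_{\{x=y\}}$. Hence, for a stationary flux $B$ with components in $\mathcal C$ and for $f=\sum_i\nabla^*_{b_i}B_{b_i}$,
\[-\mathcal SB_b-\grad(\alpha\dv B)_b=\vp\nabla_b\hat f+\vp\sum_{b'}\nabla_{b'}^*(\nabla_{b'}B_b-\nabla_bB_{b'}).\]
So $A$ is orthogonal to the range of $-\mathcal S-\grad\alpha\dv$ on $\mathcal C^d$. The operator $-\grad\alpha\dv$ is bounded and nonnegative.

We claim that $\mathcal S$ is essentially self-adjoint on $\mathcal C$. For bounded local $f$, the function $\mathcal S^nf$ is a sum of at most $C^nn!$ terms, since each new edge must touch the support of $f$ or an earlier edge. Each term is bounded by $C^n\prod_{j\leq n}(\eta_{x_j}+n)$ for some sites $x_j$, and so has $L^2$ norm at most $(Cn)^n$. Thus $\norm{\mathcal S^nf}_{L^2}\leq C^n(2n)!$. A semibounded symmetric operator with a total set of such vectors is essentially self-adjoint \cite[Theorem~X.40]{RS}.

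It follows that $A$ is in the domain of the closure of $\mathcal S$, and that $-\mathcal SA-\grad(\alpha\dv A)=0$. Both operators are nonnegative, so each $A_{b_i}$ has zero Dirichlet form. It is then invariant under jumps of particles, and hence under finite permutations of the sites. By the Hewitt--Savage law it is constant, and so $A=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_short} for $d\geq3$]
\textbf{The cell problem.} Let $k_\infty\in\ell^2$ be the gradient of the Green function of $\Z^d$, and let $A^r=k_\infty*\xi$. This flux has mean zero and $-\dv A^r=\xi$. Therefore
\[\langle A^r,\nabla\hat f\rangle_r=E_r[\xi_0D_0\hat f]=\sum_xE_r[W_xf].\]
So $\vp\kappa(r)$ is the squared norm of the projection of $A^r$ onto the closure of the gradients. Let $\gamma>0$. Lemma~\ref{lem_hodge} provides $f$ and a curl $C$ with
\begin{equation}\label{cell}
\|A^r-\vp\nabla\hat f-C\|_r<\gamma.
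\end{equation}
By orthogonality, this implies
\begin{equation}\label{cell2}
\sum_xE_r[W_xf]=\kappa(r)+O(\gamma)\qquad\text{and}\qquad\vp\|\nabla\hat f\|_r^2=\kappa(r)+O(\gamma).
\end{equation}
For fixed $(f,\Omega)$, the left side of \eqref{cell} is continuous in $r$. Take a compact interval that contains the ranges of all $\rho^N$. A smooth partition of unity then gives finite combinations $f^r=\sum_j\varpi_j(r)f_j$ and $\Omega^r=\sum_j\varpi_j(r)\Omega_j$ for which \eqref{cell} holds on the whole interval. In particular, \eqref{cell2} shows that $\kappa$ is continuous. We choose
\[U=\sum_xG_x\,\tau_xf^{\rho_x}.\]

\textbf{The flux term.} Let $x_b$ be the initial point of $b$. On $\TT_N$ define
\[\Omega^N_{b'b}=\frac12\sum_{x\in(x_b,x_{b'})}G_x\,\Omega^{\rho_x}_{b'b}\qquad\text{and}\qquad C^N_b=\sum_{b'}\nabla_{b'}^*\Omega^N_{b'b},\]
where the first sum has two terms and the adjoints are taken in $L^2(\nu_t)$. These adjoints commute and $\Omega^N$ is antisymmetric, so $\nabla^*C^N=0$ exactly. We may thus subtract $C^N$ from the flux in \eqref{decomp}.

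Write $k_{0,\ve N}=k'+k''$, where $k'$ is a fixed finitely supported kernel with $|k'-k_\infty|_2\leq\gamma$. By \eqref{kernel}, $|k''|_2\leq\gamma+o(1)$ and $|k''|_1\leq C\ve N+O(1)$. Lemma~\ref{lem_static}(ii) gives
\[\norm{\cE(k''*(G\xi))}_{Cp,\nu}\leq C(\gamma^2+\ve^2+o(1))\om.\]
The remaining flux $k'*(G\xi)-s\nabla U-C^N$ is bounded and local. Near $x$ it agrees up to $O(N^{-1})$ with $G_x$ times a stationary flux at density $\rho_x$, whose norm is $O(\gamma)$ by \eqref{cell}. By the law of large numbers, its energy $\cE$ has norm at most $C(\gamma^2+o(1))\om$. By \eqref{ito}, the flux term is at most $C(\gamma+\ve+o(1))\om$, with $C$ independent of $\gamma$ and $\ve$.

\textbf{The drift term.} The family $\zeta^U$ is local and $O(N^{-1})$. By \eqref{BG}, its centered part contributes $O(p/N)$. Stationary gradients have mean zero, so $E_\nu[\nabla_bU]=O(N^{-1})$ and $E_\nu[\zeta_x^U]=O(N^{-2})$. The means contribute $\sum_xE_\nu[\zeta^U_x]\bar g_x/\vp_x$, whose norm is $O(N^{-2}\sqrt{pN^d})=o(\om)$.

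\textbf{The constant and the brackets.} The law of large numbers gives $\|\mathcal B-\bar{\mathcal B}\|_p=o(\om)$. By \eqref{Theta}, \eqref{Bmean} and \eqref{cell2}, $\bar{\mathcal B}=\om(\Gamma_1+O(\gamma)+o(1))$. The law of large numbers also applies to \eqref{brackets}. It shows that $\langle X\rangle/\om$ converges to
\[2\iint G^2\vp\,\|\nabla\hat f^\rho\|_\rho^2=2\Gamma_2+O(\gamma).\]
Since $E_\nu[\nabla_bU]=O(N^{-1})$, it also gives $\langle X,M(h)\rangle=o(N^{d/2-1})$. The integrands of $X$ are $O(N^{-2})$. Taking $\gamma$ and $\ve$ small completes the proof.
\end{proof}

\subsection{Dimension two}
Here $p=\log N$, and we write $A\lesssim B$ if $A\leq C(\log N)^CB$. By a \emph{polynomial} we mean a sum of boundedly many expressions
\[\sum_{x_1,\dots,x_n\text{ distinct}}c_{x_1\dots x_n}\psi^1_{x_1}\cdots\psi^n_{x_n},\]
where $n\geq1$ is bounded and the $\psi^i_x$ are centered functions of $\eta_x$ with uniform polynomial growth. Its \emph{size} is the $\ell^2$ norm of its coefficients.

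\begin{lem}\label{lem_poly}
Let $d=2$.
\begin{enumerate}[(i)]
\item A polynomial of size $\sigma$ has norm $\norm\cdot_{Cp,\nu}\lesssim\sigma$.
\item For every flux, $\|\int_0^T\nabla^*A\,dt\|_p\lesssim\max_b\norm{A_b}_{Cp,\nu}$.
\item Suppose that $\sum_xc_x\zeta_x$ is a polynomial of size at most $\sigma|c|_2$ for every $c$. Then $\|\int_0^TD^*\zeta\,dt\|_p\lesssim\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), order the sites and group the terms by their last site. This gives martingale differences $d_j$, and Burkholder's inequality gives $\|\sum d_j\|^2_{q}\leq Cq^2\sum\|d_j\|^2_{q}$. Now use induction on $n$ and $\|\psi^i_x\|_{q,\nu}\leq Cq^C$.

For (ii), the identity $E_\nu|a_x^*f|^q=E_\nu[(g(\eta_x+1)/\vp_x)^{q-1}|f|^q]$ gives $\norm{a_x^*f}_{q,\nu}\leq Cq\norm f_{2q,\nu}$. There are $2N^2$ edges, so the claim follows from \eqref{ito}.

For (iii), use \eqref{flow}. The components of $k_{0,\infty}*\zeta$ have size at most $C\sigma\sqrt{\log N}$, and $\bar\zeta$ has size at most $\sigma/N$. The operator $\sum_xD_x^*$ either adds a factor $\bar g_x/\vp_x$ at a new site, or replaces a factor $\psi_x$ by the centered function $D_x^*\psi_x$. So $D^*\bar\zeta$ is a polynomial of size at most $C\sigma$. We conclude by (i), (ii) and \eqref{transfer}.
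\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_short} for $d=2$]
\textbf{The corrector.} Fix a small $\gamma>0$. Put $\ell=N^\gamma$, $L=N^{1-\gamma}$, $L'=N^{1-\gamma/2}$ and $k=k_{\ell,L}$. Let $K$ be the kernel $\int_{\ell^2}^{L^2}\hk_s\,ds$, set to zero beyond $L'$ lattice steps from the origin. The removed part is smaller than any power of $N$, so $\grad K=k$ to this accuracy. We have $|K|_1\leq L^2$ and $|K|_2\leq CL$. Since $\hk_s(0)\sim(4\pi s)^{-1}$ for $1\ll s\ll N^2$, formula \eqref{kernel} gives
\begin{equation}\label{log}
K(0)\sim|k|_2^2\sim\frac{1-2\gamma}{2\pi}\log N.
\end{equation}
We choose
\[U=\frac12\sum_{x,y}J_{xy}\bar\eta_x\bar\eta_y,\qquad J_{xy}=\frac12\Big(\frac{\beta_x}{\vp_x}+\frac{\beta_y}{\vp_y}\Big)K(x-y).\]
Then $D_xU=(J\bar\eta)_x+\frac12J_{xx}$, so $E_\nu[\nabla_bU]=O(N^{-1}\log N)$. The smooth coefficients vary by $O(L'/N)$ over the range of $K$. By Lemma~\ref{lem_poly}(i),
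\begin{equation}\label{match}
\norm{s_b\nabla_bU-(k*(\beta\bar\eta))_b}_{Cp,\nu}\lesssim\frac{L'}N|k|_2+\frac{|K|_2}N\lesssim N^{-\gamma/2}.
\end{equation}

\textbf{The flux term.} We have $k_{0,\ve N}=k_{0,\ell}+k+k_{L,\ve N}$. By \eqref{kernel}, \eqref{ito} and Lemma~\ref{lem_static}(ii), the first and last kernels contribute at most $C(\sqrt\gamma+\ve+o(1))\om$. In the middle term we substitute $G_y\xi_y=\beta_y\bar\eta_y+D_y^*\xi'_y$. By \eqref{match} and Lemma~\ref{lem_poly}(ii), the linear part cancels with $s\nabla U$ up to an error $o(1)$.

For the other part, put $\theta=\hk_{\ell^2}-\hk_{L^2}$, so that $|\theta|_2\leq C/\ell$. By \eqref{flow}, and because the $D_x^*$ commute, its integrand is
\[\sum_{x,y}\theta(x-y)D_x^*D_y^*\xi'_y=D^*\zeta,\qquad\zeta_y=\theta(0)D_y^*\xi_y'+\sum_{x\neq y}\theta(x-y)\frac{\bar g_x}{\vp_x}\xi'_y.\]
Lemma~\ref{lem_poly}(iii) applies with $\sigma=C/\ell$, so this part is also $o(1)$.

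\textbf{The drift term.} The centered part of $\zeta^U$ is linear in $\bar\eta$. Its matrix has absolute row and column sums at most $CN^{-1}(|\grad K|_1+|K|_1/N)\leq CL/N$. So Lemma~\ref{lem_poly}(iii) applies with $\sigma=CL/N$. The means $E_\nu[\zeta_x^U]=O(N^{-2}\log N)$ contribute a polynomial of size $O(N^{-1}\log N)$. Hence the drift term is $o(1)$.

\textbf{The constant.} We have
\[\partial_tU+\sum_x\dot\rho_xD_xU=\frac12\sum_{x,y}\partial_tJ_{xy}\,\bar\eta_x\bar\eta_y+\sum_x(\dot\rho_x-\partial_t\rho_x)(J\bar\eta)_x+\frac12\sum_x\dot\rho_xJ_{xx}.\]
After centering, this function and $U$ are polynomials of size at most $CNL$. Therefore $\|\mathcal B-\bar{\mathcal B}\|_p\lesssim L/N$. Only the diagonal of $J$ contributes to \eqref{Bmean}. By \eqref{Theta}, Lemma~\ref{lem_site} and \eqref{log},
\[\bar{\mathcal B}=K(0)\iint\frac{\beta\,\Phi''\chi^2}{2\vp}\,\frac{\partial_t\rho}\vp+o(\om)=(1-2\gamma)\,\om\Gamma_1+o(\om),\]
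where we used $\beta\Phi''\chi^2/(2\vp)=2\pi\kappa G$.

\textbf{The brackets.} Both integrands in \eqref{brackets} are $N^{-2}$ times a sum of $4N^2$ functions of norm $\lesssim1$ and range $O(L')$. We split them into $O(L'^2)$ independent families and apply Burkholder's inequality to each. This shows that the integrands differ from their means by $\lesssim L'/N$. The mean of the mixed bracket is $o(1)$, because $E_\nu[\nabla_bU]=o(1)$. By \eqref{match} and \eqref{log}, the mean of $\langle X\rangle$ is
\[2|k|_2^2\iint\frac{\beta^2\chi}\vp+o(\om)=2(1-2\gamma)\,\om\Gamma_2+o(\om).\]

Finally we delete from $X$ the integrands that exceed $N^{-1}$ in modulus. By Bernstein's inequality, the event $|\nabla_bU|>N$ has $\nu_t$-probability at most $Ce^{-cN}$. By \eqref{transfer}, the deletion changes the brackets by $o(1)$ in $\norm\cdot_p$, and changes $X$ in $L^1(\tP)$ by less than any power of $N$. It therefore does not affect the probability bound. Taking $\gamma$ and $\ve$ small completes the proof.
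\end{proof}

\section{The expansion}\label{sec_main}

We first treat a unique nondegenerate maximizer. We do so along convergent sequences of observables, and this uniformity will then allow us to remove the hypothesis.

\subsection{Nondegenerate maxima}
Let $\mathcal W$ be an isonormal Gaussian process on $\cH$, and put $\cY_t(\psi)=\mathcal W(h^{t,\psi})$. Let $\mathsf P(s,x;t,y)$ be the fundamental solution of \eqref{backward}. For $d=1$ define
\begin{equation}\label{mean}
\begin{aligned}
\mathfrak m={}&\frac12\iint\big(G\Phi''(\rho)\big)(t,y)\int_0^t\!\!\int_{\TT}\partial_s(\rho-\chi)(s,x)\,\mathsf P(s,x;t,y)^2\,dx\,ds\,dy\,dt\\
&+\frac12\E\,\sF''(\Lambda\rho)[\Lambda^0\cY,\Lambda^0\cY].
\end{aligned}
\end{equation}
The integral converges because $\int\mathsf P^2\,dy\leq C(t-s)^{-1/2}$. For a Hilbert--Schmidt operator $\cK$ with eigenvalues $\mu_j$, recall that ${\det}_2(1-\cK)=\prod_j(1-\mu_j)e^{\mu_j}$.

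\begin{thm}\label{thm_nondeg}
Let Assumption~\ref{as} hold, let $F_N\to F$, and assume that $\cM(F)=\{\rho\}$ with $\rho$ nondegenerate.
\begin{enumerate}[(1)]
\item If $d\geq2$, then $\log Z_N(F_N)=N^d\Psi(F_N)+\om(\Gamma(\rho)+o(1))$.
\item If $d=1$, then $\cK$ is Hilbert--Schmidt and
\[Z_N(F_N)\,e^{-N\Psi(F_N)}\to e^{\mathfrak m}\,{\det}_2(1-\cK)^{-1/2}.\]
Under $\Q_N^{F_N}$, the variables $Y_t(\psi)$ converge in finite-dimensional distributions to a centered Gaussian family with covariance $\langle h^{t,\psi},(1-\cK)^{-1}h^{t',\psi'}\rangle$.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition~\ref{prop_reg} we have $\rho^N\to\rho$ in $C^\infty$, so Sections~\ref{sec_long} and~\ref{sec_short} apply. By Lemma~\ref{lem_RN} it suffices to evaluate $\tE e^{R_N}$. Fix $\delta_0\in(0,1)$ with $\cK\leq1-\delta_0$. For small $\delta$, the form in Proposition~\ref{prop_long} satisfies
\begin{equation}\label{coercive}
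q(x)\leq\tfrac12(1-\delta_0/2)|x|^2.
\end{equation}

\textit{Step 1: Macroscopic values of $R_N$.} By Proposition~\ref{prop_conc}, $N^{-d}R_N\to0$ in $\Q_N^{F_N}$-probability. Hence there is a sequence $r_N=o(N^d)$ with
\[\tE e^{R_N}=(1+o(1))\,\tE[e^{R_N};R_N\leq r_N].\]

\textit{Step 2: Intermediate values.} We claim that, for $K$ and $N$ large,
\begin{equation}\label{tail}
\tP(R_N>p)\leq e^{-(1+\delta_0/4)p}\qquad\text{whenever }K\om\leq p\leq r_N.
\end{equation}
Otherwise the inequality fails along a subsequence, for some admissible $p$ with $p/\om\to\infty$. At such a speed, $R^{\rm lat}$ and $b$ are $o(p)$. By \eqref{short_bound} and Proposition~\ref{prop_long} with $\ve$ small, $\norm{R_N-q(\mathbf M)}_p\leq2\delta p$ for large $N$. We apply Lemma~\ref{lem_md} to $\sqrt p\,\mathbf M$. With \eqref{coercive} and Markov's inequality, it gives
\[\tP(R_N>p)\leq\tP\big(q(\mathbf M)\geq(1-\sqrt\delta)p\big)+(2\sqrt\delta)^p\leq\exp\Big(-\frac{1-\sqrt\delta}{1-\delta_0/2}\,p+o(p)\Big)+(2\sqrt\delta)^p.\]
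For small $\delta$ this is a contradiction, which proves \eqref{tail}. Summing over unit intervals, we find
\begin{equation}\label{UI}
\tE[e^{R_N};K\om<R_N\leq r_N]\leq Ce^{-\delta_0K\om/4}.
\end{equation}
It remains to evaluate $\tE e^{R_N\wedge K\om}$ for large fixed $K$.

\textit{Step 3: The case $d\geq2$.} Let $p=\om$. Let $\Gamma_0=\frac1{12}\iint\sum_i\partial_i^2u\,\partial_i^2v$ if $d\geq3$, and $\Gamma_0=0$ if $d=2$. Choose $\ve$ so small that Proposition~\ref{prop_short} applies with $\delta$, and Proposition~\ref{prop_long} applies with $\delta e^{-1/\delta}$. Put
\[R'=\om(\Gamma_0+\Gamma_1)+X+q(\mathbf M).\]
By these propositions and Lemma~\ref{lem_RN}, $\tP(|R_N-R'|>3\delta\om)\leq e^{-\om/(2\delta)}$ for large $N$.

By Lemma~\ref{lem_md}, the pair $(X/\om,\mathbf M/\sqrt{\om})$ satisfies a large deviations principle at speed $\om$, with rate function $x_0^2/(4\Gamma_2')+|x|^2/2$. If $\Gamma_2'=0$, the first term is read as the constraint $x_0=0$. For large $K$, Varadhan's lemma and \eqref{coercive} give
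\begin{align*}
\lim_{N\to\infty}\frac{\log\tE e^{R'\wedge K\om}}{\om}&=\sup_{x_0,x}\Big\{\big(\Gamma_0+\Gamma_1+x_0+q(x)\big)\wedge K-\frac{x_0^2}{4\Gamma_2'}-\frac{|x|^2}2\Big\}\\
&=\Gamma_0+\Gamma_1+\Gamma_2'.
\end{align*}
The exceptional event contributes at most $e^{(K-1/(2\delta))\om}$. Letting $\delta\to0$, we obtain $\om^{-1}\log\tE e^{R_N\wedge K\om}\to\Gamma_0+\Gamma_1+\Gamma_2$. By \eqref{sum}, this limit is $\Gamma(\rho)$. Step 1 and \eqref{UI} with $K$ large now prove (1).

\textit{Step 4: The case $d=1$.} Let $p=2$. We apply the central limit theorem to the initial data and, conditionally on them, to the martingales. It shows that the $M(h)$ converge jointly in law to the $\mathcal W(h)$. By Lemma~\ref{lem_linear} and the truncations in the proof of Proposition~\ref{prop_long}, the variables $R^{\rm long}_\ve+R^{\rm obs}$ and $Y_t(\psi)$ converge jointly to $\cR_\ve(\cY)$ and $\cY_t(\psi)$. This holds for any finite number of choices of $\ve$, $t$ and $\psi$.

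The variable $\cR_\ve(\cY)$ is its mean plus the element of the second Wiener chaos associated with $\frac12\cK_\ve$. By \eqref{short_bound} and Fatou's lemma,
\[\norm{\cR_\ve(\cY)-\cR_{\ve'}(\cY)}_{L^2}\leq C(\sqrt\ve+\sqrt{\ve'}).\]
So $\cK_\ve$ converges in Hilbert--Schmidt norm, necessarily to $\cK$. To compute the mean, we differentiate $\int\chi\psi_s\psi'_s$ along two solutions of \eqref{backward} and use \eqref{rho_eq}. This gives
\[\E[\cY_t(\psi)\cY_t(\psi')]=\int\chi_t\psi\psi'+\int_0^t\!\!\int\partial_s(\rho-\chi)\,\psi_s\psi'_s.\]
The first term cancels the constant $\int\beta$ in \eqref{Reps}. Dominated convergence in the second term gives $\E\,\cR_\ve(\cY)\to\mathfrak m$.

Using \eqref{short_bound} once more, we conclude that $R_N$ converges in law, jointly with the $Y_t(\psi)$, to
\[R_\infty=\mathfrak m+\frac12\sum_j\mu_j\big(\mathcal W(z^j)^2-1\big),\]
where $(z^j)$ is an orthonormal basis with $\cK z^j=\mu_jz^j$. By Step 1 and \eqref{UI}, the variables $e^{R_N}$ are uniformly integrable. Hence $\tE e^{R_N}\to\E e^{R_\infty}=e^{\mathfrak m}{\det}_2(1-\cK)^{-1/2}$. Under the law tilted by $e^{R_\infty}$, the $\mathcal W(z^j)$ are independent centered Gaussians with variances $(1-\mu_j)^{-1}$. This proves (2).
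\end{proof}

\subsection{Arbitrary observables}

\begin{thm}\label{thm_general}
Let Assumption~\ref{as} hold and let $F$ be an observable.
\begin{enumerate}[(1)]
\item If $d\geq3$, then $\log Z_N(F)=N^d\Psi(F)+N^{d-2}(\Gamma^*+o(1))$, where $\Gamma^*=\max_{\cM(F)}\Gamma$. Under $\Q_N^F$, the path $\pi^N$ satisfies a large deviations principle at speed $N^{d-2}$, with the good rate function equal to $\Gamma^*-\Gamma$ on $\cM(F)$ and to $+\infty$ elsewhere.
\item If $d\leq2$, then $\log Z_N(F)=N^d\Psi(F)+O(\log N)$.
\end{enumerate}
\end{thm}

\begin{proof}
For a set $A$ of paths, write $Z_N(A)=Z_N(F)\,\Q_N^F(\pi^N\in A)$. When $d=1$, let $\Gamma(\rho)$ denote the logarithm of the limit in Theorem~\ref{thm_nondeg}(2) for the observable $F-P_\rho$.

\textit{Step 1: The lower bound.} Let $O$ be open and let $\rho\in O\cap\cM(F)$. Since $P_\rho\geq0$,
\[Z_N(O)\geq Z_N(F-P_\rho)\,\Q_N^{F-P_\rho}(\pi^N\in O).\]
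The last factor tends to one by Proposition~\ref{prop_conc}. By Lemma~\ref{lem_second} and Theorem~\ref{thm_nondeg},
\begin{equation}\label{lower}
\log Z_N(O)\geq N^d\Psi(F)+\om(\Gamma(\rho)+o(1)).
\end{equation}

\textit{Step 2: The upper bound.} Let $A$ be closed, and consider a subsequence along which $\Q_N^F(\pi^N\in A)=e^{-o(N^d)}$. Let $\Q_N$ be the law conditioned on this event. By Proposition~\ref{prop_conc}, the law of $\pi^N$ under $\Q_N$ converges along a further subsequence. Choose $\rho$ in the support of the limit, so that $\rho\in A\cap\cM(F)$. There are numbers $\delta_N\to0$ with
\[\Q_N\big(|\Lambda_*(\pi^N-\rho)|\leq\delta_N\big)\geq N^{-1}.\]

Let $n_N\to\infty$ be arbitrary, and let $\Lambda_*^N$ consist of the first $n_N$ coordinates of $\Lambda_*$. The ball of radius $\delta_N$ in $\R^{n_N}$ is covered by at most $(3N^d)^{n_N}$ balls of radius $N^{-d}$ with centers in it. So there is a point $z_N\to0$ for which the event $|\Lambda^N_*(\pi^N-\rho)-z_N|\leq N^{-d}$ has $\Q_N$-probability at least $N^{-Cn_N}$. Define
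\[F_N(\pi)=F(\pi)-\vartheta\big(|\Lambda_*^N(\pi-\rho)-z_N|^2\big).\]
On that event $N^dF\leq N^dF_N+1$, and therefore $Z_N(A)\leq eN^{Cn_N}Z_N(F_N)$. Moreover $F_N\to F-P_\rho$ in the sense of Definition~\ref{def_obs}, and $\Psi(F_N)\leq\Psi(F)$. By Lemma~\ref{lem_second} and Theorem~\ref{thm_nondeg},
\begin{equation}\label{upper}
\log Z_N(A)\leq N^d\Psi(F)+\om(\Gamma(\rho)+o(1))+Cn_N\log N.
\end{equation}

\textit{Step 3: The conclusion.} Let $d\geq3$, and choose $n_N$ with $n_N\log N=o(N^{d-2})$. The function $\Gamma$ is continuous on the compact set $\cM(F)$. Taking $O$ and $A$ to be the whole space in \eqref{lower} and \eqref{upper} proves the expansion. Subtracting the expansion from \eqref{lower} and \eqref{upper} gives the two large deviations bounds. Here we use that subsequences along which $\Q_N^F(\pi^N\in A)\leq e^{-cN^d}$ satisfy the upper bound trivially.

Let $d\leq2$. The lower bound follows from \eqref{lower}. Suppose that $(\log Z_N(F)-N^d\Psi(F))/\log N$ tends to infinity along a subsequence. Choosing for $n_N$ the integer part of its square root contradicts \eqref{upper}. This completes the proof.
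\end{proof}

\end{document}
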